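# Quantum Frobenius morphisms and reductive Drinfeld doubles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Lie bialgebras have a quantum Frobenius morphism. If a Frobenius kernel in characteristic $p\ge5$ is quantized at a $p$-th root of 1, then the quadratic form of its Drinfeld double satisfies $Q(x^{[p]})=Q(x)^p$. For $p$ large with respect to the dimension, this is the only obstruction. Consequently, a Lie bialgebra over a number field has a quantized hyperalgebra with a quantum Frobenius morphism at infinitely many primes if and only if its double is reductive. We also find, for every $p\geq 5$, the simple restricted Lie algebras whose restricted enveloping algebra lifts to a Hopf algebra over $W(k)[\sqrt[p]{1}\,]$. They are the classical ones, and the Witt algebra for $p=5,7$.

## Introduction

Let $G$ be a semisimple group with its standard Poisson structure, and let $\varepsilon$ be a root of 1 of odd order. At $q=\varepsilon$, Lusztig's quantized hyperalgebra maps onto Kostant's hyperalgebra by the *quantum Frobenius morphism*, whose kernel is the *small quantum group*. When the order is a prime $p$, these objects lift to characteristic zero the Frobenius morphism of $G$ and the restricted enveloping algebra $u(\mathfrak g)$ ([Lu1], [Lu2], [DL]). The dual Poisson group has a similar theory ([DKP], [Ga1]), which Gavarini and Rakić made explicit over the integers in type A [GR].

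Every Lie bialgebra in characteristic zero has a formal quantization [EK], but that construction gives no information at roots of 1. Two questions therefore arise. Which Lie bialgebras have a quantum Frobenius morphism? And do the non-classical simple Lie algebras of characteristic $p$ have small quantum groups?

In this paper we answer both questions for roots of 1 of prime order. The key is the identity
$$Q\big(x^{[p]}\big)=Q(x)^p ,\tag{$*$}$$
which holds in the Drinfeld double of any Lie bialgebra that has a small quantum group (Theorem 3.4). It is a noncommutative counterpart of the Tate–Oort relation between the parameters of a group scheme of order $p$ and of its dual [TO]. We prove three results with it.

* When $p$ is large with respect to the dimension, $(*)$ is necessary and sufficient for a small quantum group to exist (Theorem 5.2).
* A Lie bialgebra over a number field has a quantum Frobenius morphism at infinitely many primes exactly when its double is reductive (Theorem 5.3).
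* For $\mathfrak g$ simple restricted over an algebraically closed field $k$ of characteristic $p\ge5$, the Hopf algebra $u(\mathfrak g)$ lifts to $W(k)[\varepsilon]$ exactly when $\mathfrak g$ is classical, or is the Witt algebra with $p=5$ or $7$ (Theorem 5.4).

The obstruction applies to algebraic and formal quantizations alike. The quantized hyperalgebras that we construct are defined over $\mathbb Z_p[[q-1]]$.

Several earlier works are close. Bezrukavnikov and Kaledin studied central $p$-th powers in quantizations in equal characteristic [BK], and Kaledin discussed the analogy with quantum groups at roots of 1 [Ka]. Lemmas 1.3 and 1.5 are variants of lemmas in [BK]. Belavin–Drinfeld structures were quantized explicitly in [ESS], and their small quantum groups over $\mathbb C$ are studied in [Ne]. Grunspan deformed the restricted enveloping algebra of the Witt algebra within characteristic $p$ [Gr]. Our two Witt lifts are integral forms of known pointed Hopf algebras of types $B_2$ and $G_2$ ([AG], [GJ]).

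As in [GR], we use two integral forms of one Hopf algebra, related by the quantum duality principle ([Dr], [Ga2]). Comparing $p$-th powers in them computes the Cartier operator on the symplectic form of the double (§§2–3). The converse combines Delorme's classification of Manin triples [De] with Ševera's version [Se] of the Etingof–Kazhdan construction, applied to Lusztig's integral form (§4). A short list of symbols is given at the end.

## § 1 Geometrical background and $p$-th powers

**1.1 Lie bialgebras.** Lie algebras are finite dimensional. The double of a Lie bialgebra $(\mathfrak g,\delta)$ is $\mathfrak d=\mathfrak g\oplus\mathfrak g^*$, with its invariant form $(\ ,\ )$, and $Q(x):=\frac12(x,x)$. An element $c$ is a *sandwich* if $(\operatorname{ad}c)^2=0$. Elements of abelian ideals are sandwiches.

Throughout, $k$ is a perfect field of characteristic $p\ge5$. A *restricted Lie bialgebra* is a Lie bialgebra over $k$ with a $p$-map on $\mathfrak g$; no compatibility with $\delta$ is assumed. The functor $\mathfrak g\mapsto\operatorname{Spec}u(\mathfrak g)^*$ identifies restricted Lie algebras with finite group schemes of height at most one. In particular, a 1-cocycle on such a group is determined by its derivative.

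**1.2 The Cartier operator.** These groups are schemes of the form $X=\operatorname{Spec}k[x_1,\dots,x_m]/(x_i^p)$. By the Künneth formula, the de Rham cohomology of $X$ is the exterior algebra on the classes of the $x_i^{p-1}dx_i$. Hence there is a $p^{-1}$-semilinear ring isomorphism
$$C\colon H^\bullet_{dR}(X)\longrightarrow\textstyle\bigwedge^\bullet T_0^*X,\qquad C(f^{p-1}df)=d_0f ,$$
natural in $X$. We apply $C$ to closed forms.

**Lemma 1.3** (cf. [BK], Lemma 2.1). *Let $V$ be a vector field on $X$, with value $V_0$ at the origin.*

*(a) If $\alpha$ is a closed 1-form, then $\alpha(V^p)-V^{p-1}(\alpha(V))=(C\alpha)(V_0)^p$.*

*(b) If a 2-form $\Omega$ and its contraction $\iota_V\Omega$ are closed, then $C(\iota_{V^p}\Omega)=\iota_{V_0}C\Omega$.*

*Proof.* Claim (a) is trivial for exact forms. For $f^{p-1}df$ it is Hochschild's identity $V^{p-1}(f^{p-1}Vf)=f^{p-1}V^pf-(Vf)^p$.

The operator $j=\iota_{V^p}-L_V^{p-1}\iota_V$ anticommutes with $d$, so it acts on cohomology. For closed 1-forms $\alpha,\beta$, the Leibniz rule gives
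$$j(\alpha\wedge\beta)=j(\alpha)\beta-j(\beta)\alpha-d\sum_{i=0}^{p-2}(-1)^i\,V^i(\alpha(V))\,V^{p-2-i}(\beta(V)).$$
By (a), $Cj=\iota_{V_0}C$ on $H^2_{dR}$. In (b) we have $L_V\Omega=0$, so $j\Omega=\iota_{V^p}\Omega$. ∎

**1.4 Roots of 1.** Let $W=W(k)$ be the ring of Witt vectors and $\varepsilon$ a primitive $p$-th root of 1. Put $\mathcal O=W[\varepsilon]$ and $\hbar=\varepsilon-1$. Then $\mathcal O/\hbar=k$ and
$$p\equiv-\hbar^{p-1}\pmod{\hbar^p}.\tag{1.1}$$

**Lemma 1.5.** *If an $\mathcal O$-algebra $B$ is commutative modulo $\hbar$, then $x\mapsto x^p$ induces a ring homomorphism $\operatorname{pw}\colon B/\hbar B\to B/pB$.*

*Proof.* In $B/pB$, iterated commutators of $p$ elements vanish. By Jacobson's formula the $p$-th power map is therefore additive. It has central image and kills $\hbar B$. Multiplicativity follows from $2xy=(x+y)^2-x^2-y^2+[x,y]$. ∎

## § 2 Small quantum groups and their dual integral forms

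**2.1 Small quantum groups.** Let $\mathfrak g$ be a restricted Lie algebra of dimension $n$. A *lift* of $u(\mathfrak g)$ is a Hopf algebra $\mathfrak u$, finite and free over $\mathcal O$, with $\mathfrak u/\hbar\mathfrak u=u(\mathfrak g)$. The map $(\Delta-\Delta^{op})/\hbar$ induces a co-Poisson structure $\delta$ on $u(\mathfrak g)$, and so makes $\mathfrak g$ a Lie bialgebra.

Put $A=\mathfrak u^*$, with augmentation ideal $I$. We call $\mathfrak u$ a *small quantum group* for $(\mathfrak g,\delta)$ if
$$f^p\in pA\qquad\text{for all } f\in I.\tag{2.1}$$
This says that $A$ is a Frobenius kernel modulo $p$, where Lemma 1.5 provides a Frobenius map.

**Lemma 2.2.** *If $\mathfrak g=[\mathfrak g,\mathfrak g]$, every lift of $u(\mathfrak g)$ is a small quantum group.*

*Proof.* Suppose that $f^p\in\hbar^jA$ for all $f\in I$, where $1\le j<p-1$. This is true for $j=1$. Lemma 1.5 for $A\otimes A$ gives $\Delta(f^p)\equiv f^p\otimes1+1\otimes f^p$ modulo $\hbar^{j+1}$. So $\hbar^{-j}f^p$ reduces to a primitive element of $u(\mathfrak g)^*$, that is, a derivation $u(\mathfrak g)\to k$. It vanishes because $\mathfrak g$ is perfect. We may therefore replace $j$ by $j+1$. ∎

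**2.3 Quantum Frobenius morphisms.** Let $\mathcal G$ be a smooth affine or formal group over $W$. Let $H$ be a flat Hopf $\mathcal O$-algebra, complete in the formal case, with $H/\hbar H=k[\mathcal G]$. A *quantum Frobenius morphism* is a Hopf morphism $\phi\colon W[\mathcal G]\to H$, semilinear for the Frobenius of $W$, which has central image and satisfies
$$\phi(f)\equiv\operatorname{pw}(f\bmod p)\pmod{pH}.\tag{2.2}$$
By Lemma 1.5, it suffices to check (2.2) on generators. For instance, it holds for the map $\bar t_{ij}\mapsto t_{ij}^p$ of quantum $GL_n$ ([GR], §2.4).

A *quantized hyperalgebra* for a Lie bialgebra $\mathfrak g$ over $W$ is a topologically free Hopf algebra $\mathfrak U$ over $W[[q-1]]$ with two properties. At $q=1$ it is the $p$-adically completed hyperalgebra of a formal group with Lie algebra $\mathfrak g$, and $(\Delta-\Delta^{op})/(q-1)$ induces the cobracket. A quantum Frobenius morphism for $\mathfrak U$ means one for $H=(\mathfrak U|_{q=\varepsilon})^*$.

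**Lemma 2.4.** *A quantum Frobenius morphism yields a small quantum group for the restricted Lie bialgebra of $\mathcal G_k$.*

*Proof.* Let $J\subset H$ be generated by the image of the augmentation ideal, and put $A=\varprojlim H/(J+\hbar^mH)$. The Frobenius morphism of $\mathcal G_k$ is flat. By the local flatness criterion, the $\mathcal O$-linear extension of $\phi$ is flat modulo each $\hbar^m$. Hence $H/(J+\hbar^mH)$ is flat over $\mathcal O/\hbar^m$. Thus $A$ is a finite free Hopf algebra whose reduction is the function algebra of the Frobenius kernel. Finally, (2.2) gives (2.1). ∎

For the rest of §2, and through Theorem 3.4, we fix a small quantum group. Write $A/\hbar A=k[G]$, with Poisson bracket induced by $\hbar^{-1}[\ ,\ ]$. Let $A^\vee\subset A[1/p]$ be the subalgebra generated by $L=\hbar^{-1}I$.

**Lemma 2.5.** *The Lie algebra $\mathfrak g^*$ has a $p$-map for which $A^\vee$ is a lift of $u(\mathfrak g^*)$. The $p$-maps of $\mathfrak g$ and $\mathfrak g^*$ extend to a $p$-map of $\mathfrak d$.*

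*Proof.* The module $L$ is closed under commutators and, by (2.1), under $p$-th powers. So $A^\vee$ is spanned by the ordered monomials with exponents less than $p$ in a basis of $L$. It is therefore finite, and free of rank $p^n$. It is a Hopf algebra, since $S(L)=L$ and $\Delta(L)\subset L\otimes1+1\otimes L+\hbar\,L\otimes L$.

Division by $\hbar$ gives a Lie morphism $\mathfrak g^*=I/(\hbar I+I^2)\to A^\vee/\hbar A^\vee$. Its image consists of primitive elements, generates the algebra, and is closed under $p$-th powers. By dimension, the morphism is injective and $A^\vee/\hbar A^\vee=u(\mathfrak g^*)$. The induced cobracket is dual to the bracket of $\mathfrak g$.

For $a\in\mathfrak g$, the operator $\operatorname{ad}_{\mathfrak d}a$ is block triangular, with off-diagonal block $\delta(a)$. The off-diagonal block of its $p$-th power is $a^{p-1}\cdot\delta(a)$, for the adjoint action. The rule $\delta(xy)=\delta(x)\Delta(y)+\Delta(x)\delta(y)$ in $u(\mathfrak g)$ shows that this is $\delta(a^{[p]})$. Thus $(\operatorname{ad}_{\mathfrak d}a)^p=\operatorname{ad}_{\mathfrak d}a^{[p]}$. The same argument applies to $\mathfrak g^*$, using $A^\vee$. Jacobson's extension theorem gives the $p$-map of $\mathfrak d$. ∎

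For a 1-form $\theta$ on $G$, define $\theta^L,\theta^R\in\mathfrak g^*\otimes k[G]$ by $\theta=(\theta^L,g^{-1}dg)=(\theta^R,dg\,g^{-1})$.

**Proposition 2.6.** *Let $f\in k[G]$ vanish at the origin. Let $T$ be the operator on $u(\mathfrak g^*)\otimes k[G]$ given by $1\otimes\{f,\ \}$ plus left multiplication by $(df)^R$. Then, for some $f_1\in k[G]$,*
$$T^p(1)=\psi^R,\qquad\text{where}\quad\psi=f^{p-1}df+df_1 .$$

*Proof.* Lift $f$ to $I$ and write $f^p=\hbar^{p-1}f_1$ with $f_1\in I$. For $h\in I$ write $\Delta h=1\otimes h+\hbar\,\Theta_h$. Then $\Theta_h\in L\otimes A$ reduces to $(dh)^R$.

Put $F=1\otimes f$. On $A^\vee\otimes A$, left multiplication by $\Delta f$ is the sum of right multiplication by $F$ and of $\hbar\tilde T$, where $\tilde T=\hbar^{-1}\operatorname{ad}F+\Theta_f$ lifts $T$. These two operators commute. The binomial theorem gives
$$F^p+\hbar^p\Theta_{f_1}=(\Delta f)^p\equiv F^p+p\hbar\,\Theta_fF^{p-1}+\hbar^p\,\tilde T^p(1)\pmod{\hbar^{p+1}}.$$
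Subtract $F^p$, divide by $\hbar^p$ and use (1.1). ∎

## § 3 The double of a small quantum group

**3.1 A 2-form on the double.** Let $D$ and $G^*$ be the height one groups of $\mathfrak d$ and $\mathfrak g^*$. Multiplication gives isomorphisms of schemes $G^*\times G\cong D\cong G\times G^*$. Accordingly, we write a point of $D$ as $\gamma g=g'\gamma'$.

Let $\varphi=\frac12(y_1^{-1}dy_1\wedge dy_2\,y_2^{-1})$, a 2-form on $D\times D$, and put
$$\Omega=(\gamma,g)^*\varphi-(g',\gamma')^*\varphi .$$
This is the Alekseev–Malkin formula for the symplectic form of the Heisenberg double [AM]. We compute $C\Omega$ in two ways.

**Lemma 3.2.** *The form $\Omega$ is closed, and $(C\Omega)(\xi,a)^p=Q\big((a+\xi)^{[p]}\big)$ for $a\in\mathfrak g$, $\xi\in\mathfrak g^*$.*

*Proof.* Put $\partial=\mathrm{pr}_1^*+\mathrm{pr}_2^*-\mathrm{mult}^*$. Let $\eta$ be the closed bi-invariant 3-form with $\eta(x,y,z)=\frac12(x,[y,z])$. The Maurer–Cartan equations give $d\varphi=\partial\eta$, so $\partial C\eta=0$. Evaluating on $(x,0),(y,0),(0,z)$ shows that $C\eta=0$.

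Hence $\eta=d\beta$ for some $\beta$, and $\tilde\varphi=\varphi-\partial\beta$ is closed. By isotropy, $\beta$ is closed on $G$ and on $G^*$. We have
$$\Omega=(\gamma,g)^*\tilde\varphi-(g',\gamma')^*\tilde\varphi+(g^*\beta-g'^*\beta)+(\gamma^*\beta-\gamma'^*\beta),$$
so $\Omega$ is closed. The maps $g,g'$ have the same differential at the origin, and so do $\gamma,\gamma'$. Therefore $C$ kills the last two brackets. With $b(x,y)=(C\tilde\varphi)\big((x,0),(0,y)\big)$ we get
$$(C\Omega)(\xi,a)=b(\xi,a)+b(a,\xi).$$

To compute $b(x,x)$, restrict to the commutative subgroup whose Lie algebra is spanned by the iterated $p$-th powers of $x$, including $x$. There $\beta$ is closed, and $\partial\beta$ contributes nothing because $C\beta$ is alternating. Each invariant 1-form $\alpha$ is closed there, and $(C\alpha)(x)^p=\alpha(x^{[p]})$ by Lemma 1.3(a). As $C$ is multiplicative, $b(x,x)^p=Q(x^{[p]})$.

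In particular $b(a,a)=b(\xi,\xi)=0$. Thus $(C\Omega)(\xi,a)=b(a+\xi,a+\xi)$, which proves the claim. ∎

**Lemma 3.3.** *We have $(C\Omega)(\xi,a)=(\xi,a)$.*

*Proof.* Write $\operatorname{Ad}_g\mathfrak g^*$ as the graph of $\rho(g)\colon\mathfrak g^*\to\mathfrak g$. Then
$$\{f,h\}=\big(\rho\,(df)^R,(dh)^R\big).\tag{3.1}$$
Indeed, $\rho$ and the right-trivialized Poisson tensor are 1-cocycles on $G$. Both have the derivative which sends $a$ to the form $(a,[\ ,\ ])$ on $\mathfrak g^*$.

For a 1-form $\theta$ on $G$, let $V_\theta$ be the vector field on $D$ whose value at $\gamma g$ is the left translate of $\theta^L(g)$. Since $\operatorname{Ad}_g\theta^L=\theta^R+\rho\theta^R$, its components are
$$\gamma^{-1}\dot\gamma=\theta^R,\qquad\dot g\,g^{-1}=\rho\theta^R,\qquad\dot g'=0,\qquad\gamma'^{-1}\dot\gamma'=\theta^L.\tag{3.2}$$
Consequently
$$2\iota_{V_\theta}\Omega=g^*\theta-(\gamma^{-1}d\gamma,\rho\theta^R)+(g'^{-1}dg',\operatorname{Ad}_{\gamma'}\theta^L).$$
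Pair $\theta^L$ with the left Maurer–Cartan form of $D$, written in the two factorizations. This shows that the last term is $(\gamma^{-1}d\gamma,\rho\theta^R)+g^*\theta$. Hence
$$\iota_{V_\theta}\Omega=g^*\theta.\tag{3.3}$$

Now take $f$ and $\psi$ as in Proposition 2.6, with $d_0f=\xi$, and put $V=V_{df}$. Regard $u(\mathfrak g^*)$ as left-invariant differential operators in the variable $\gamma$. By (3.1), (3.2) and induction, $V^m$ acts on functions of $\gamma$ as $T^m(1)$. So $V^p$ and $V_\psi$ agree on functions of $\gamma$. Both kill the functions of $g'$. These two kinds of functions generate $k[D]$, as their differentials span the cotangent space. Therefore $V^p=V_\psi$.

By (3.3) and Lemma 1.3(b), $\iota_\xi C\Omega=C(g^*\psi)$. Since $C\psi=\xi$, the value of this form on $a$ is $(\xi,a)$. ∎

As $Q(a+\xi)=(\xi,a)$, the two lemmas and Lemma 2.5 prove the following.

**Theorem 3.4.** *Let $p\ge5$, and let $\mathfrak g$ be a restricted Lie bialgebra with a small quantum group. Then $\mathfrak d$ has a $p$-map which extends that of $\mathfrak g$, preserves $\mathfrak g^*$, and satisfies $Q(x^{[p]})=Q(x)^p$ for all $x\in\mathfrak d$.* ∎

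Condition (2.1) is stable under extension of $k$, by Lemma 1.5. So we may pass to an algebraic closure when applying the theorem.

**Proposition 3.5.** *Let $\mathfrak d$ be a Lie algebra with a nondegenerate invariant symmetric form, over an algebraically closed field, and let $\mathfrak z$ be its centre.*

*(a) In characteristic $p\ge5$, suppose that a $p$-map satisfies $(*)$. Then all sandwiches are central, the $p$-map is bijective on $\mathfrak z$, and it preserves $\mathfrak z^\perp$.*

*(b) In characteristic zero, if all sandwiches are central then $\mathfrak d$ is reductive.*

*Proof.* (a) Let $c$ be a sandwich and $y\in\mathfrak d$. Put $X=\operatorname{ad}c$ and $Y=\operatorname{ad}y$. Then $X^2=0$ and $Xc=XYc=0$. Expanding $\operatorname{ad}[c,[c,y]]=0$ gives $XYX=0$.

Jacobson's formula reads
$$(\lambda c+y)^{[p]}=\lambda^pc^{[p]}+y^{[p]}+\sum_{i=1}^{p-1}\lambda^is_i .$$
Here $is_i$ is the sum of the words with $i-1$ letters $X$ and $p-i$ letters $Y$, applied to $c$. In a nonzero term, each $X$ has two letters $Y$ immediately to its right. So $s_i\ne0$ forces $p-i\ge2(i-1)$, that is, $i\le(p+2)/3<p/2$. All the products $(s_i,s_{p-i})$ thus vanish. The coefficient of $\lambda^p$ in $(*)$ now gives
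$$(c^{[p]},y^{[p]})=(c,y)^p.\tag{3.4}$$

Hence $c^{[p]}=0$ implies $c=0$. In particular, the semilinear $p$-map of $\mathfrak z$ is injective, and so bijective. Then (3.4) shows that $\mathfrak z^\perp$ is preserved. For any sandwich $c$, the element $c^{[p]}$ is central, so it equals $z^{[p]}$ for some $z\in\mathfrak z$. The sandwich $c-z$ has zero $p$-th power, whence $c=z$.

(b) Let $\mathfrak r$ be the radical. The ideal $\mathfrak r\cap\mathfrak r^\perp$ is abelian, hence central. The module $\mathfrak r^\perp\cong(\mathfrak d/\mathfrak r)^*$ has no invariants, so $\mathfrak d=\mathfrak r\oplus\mathfrak r^\perp$. If $\mathfrak r\neq\mathfrak z$, Lie's theorem gives a one-dimensional ideal of $\mathfrak r/\mathfrak z$. Its preimage is a noncentral abelian ideal of $\mathfrak d$, a contradiction. ∎

## § 4 Quantized hyperalgebras from reductive doubles

**4.1 Standard Manin triples.** Let $\mathfrak d=\mathfrak z\oplus\mathfrak d_+\oplus\mathfrak d_-$, with a nondegenerate invariant form. Here $\mathfrak z$ is abelian, and $\mathfrak d_\pm$ are split semisimple, with Chevalley generators $e_\alpha,h_\alpha,f_\alpha$ for $\alpha\in\Sigma_\pm$. Let $\mathfrak h\supset\mathfrak z$ be the Cartan subalgebra. Let $\mathfrak b$ be generated by $\mathfrak h$, the $e_\alpha$ with $\alpha\in\Sigma_+$, and the $f_\alpha$ with $\alpha\in\Sigma_-$.

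Choose subsets $\Gamma_\pm\subset\Sigma_\pm$ and a bijection $\tau\colon\Gamma_+\to\Gamma_-$ with
$$(h_{\tau\alpha},h_{\tau\beta})=-(h_\alpha,h_\beta).\tag{4.1}$$
The corresponding Levi subalgebra is $\mathfrak m_+\oplus\mathfrak m_-\oplus\mathfrak a$, with centre $\mathfrak a$. Matching Chevalley generators extends $\tau$ to $\mathfrak m_+\cong\mathfrak m_-$. Let $\mathfrak p$ be the parabolic with this Levi factor which contains $\mathfrak b$, or the one which contains the opposite Borel subalgebra. Let $\mathfrak n$ be its nilpotent radical. Any Lagrangian $\mathfrak i\subset\mathfrak a$ gives a Lagrangian subalgebra
$$\{x+\tau x\mid x\in\mathfrak m_+\}\oplus\mathfrak i\oplus\mathfrak n.\tag{4.2}$$

We call a Manin triple $(\mathfrak d,\mathfrak g,\mathfrak g^*)$ *standard* if $\mathfrak g$ and $\mathfrak g^*$ both have the form (4.2), for the same Chevalley generators. Delorme proved that *every complex Manin triple with $\mathfrak d$ reductive is isomorphic to a standard one* ([De], Proposition 8 and Théorème 5).

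The definition also makes sense over $\mathbb Z_p$, with a perfect form and with $\mathfrak i$ a direct summand. In this section we fix a standard triple over $\mathbb Z_p$ with $\mathfrak g$ of rank $n$, where $p>2n+3$. The relevant Cartan determinants are then units.

Let $D$ now denote the formal completion of the split reductive group with Lie algebra $\mathfrak d$. Direct summands of $\mathfrak h$ define formal subtori. Hence $\mathfrak g$ and $\mathfrak g^*$ integrate to formal subgroups $G$ and $G^*$.

**4.2 Lusztig's form.** Put $R=\mathbb Z_p[[\hbar]]$, $q=1+\hbar$ and $v=q^{-1/2}$. Modules, tensor products and coinvariants are $(p,\hbar)$-adically completed. A map of topologically free modules is invertible if it is so modulo $(p,\hbar)$.

Let $U$ be Lusztig's divided power algebra for $\mathfrak d$, with $v_\alpha=v^{(\alpha,\alpha)/2}$. Its toral part $U^0$ is the algebra of continuous functions $\mathfrak h^*\to R$, and $K_\alpha(\lambda)=v^{(\alpha,\lambda)}$. The relations of [Lu3] extend by continuity from integral weights to $\mathfrak h^*$. We use
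$$\Delta E_\alpha=E_\alpha\otimes K_\alpha+1\otimes E_\alpha,\qquad\Delta F_\alpha=F_\alpha\otimes1+K_\alpha^{-1}\otimes F_\alpha .$$
By the PBW theorem and Mahler's theorem, $U$ is topologically free, and $U_1:=U/\hbar U$ is the completed hyperalgebra $\operatorname{Dist}(D)$.

The universal $R$-matrix ([CP], §8.3) is
$$\mathcal R=v^{(\ ,\ )}\prod_{\beta>0}\ \sum_{m\ge0}v_\beta^{m(m-1)/2}(v_\beta-v_\beta^{-1})^m\,[m]_{v_\beta}!\;E_\beta^{(m)}\otimes F_\beta^{(m)} .$$
It converges in $U\otimes U$. We have $\mathcal R\equiv1+\hbar r$ modulo $\hbar^2$, where $-(r+r_{21})$ is the tensor inverse to the form.

At $q=\varepsilon$ we have Lusztig's Hopf morphism $\mathrm{Fr}\colon U_\varepsilon\to U_1\otimes\mathcal O$, with $\mathcal O=\mathbb Z_p[\varepsilon]$ ([Lu3], Ch. 35). It sends $E_\alpha^{(m)}$ to $e_\alpha^{(m/p)}$ if $p\mid m$ and to $0$ otherwise, and likewise for $F_\alpha$. It sends $f\in U^0$ to $\lambda\mapsto f(p\lambda)$. Since $[m]_{v_\beta}!$ vanishes at $\varepsilon$ for $m\ge p$,
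$$(\mathrm{Fr}\otimes1)\mathcal R=1=(1\otimes\mathrm{Fr})\mathcal R.\tag{4.3}$$

**Lemma 4.3.** *For a subalgebra (4.2), with formal group $G$, there is a topologically free $U$-module coalgebra $M$ which deforms $\operatorname{Dist}(D/G)$. It is generated by a group-like element $\mathbf 1$ with $\mathcal R(\mathbf 1\otimes\mathbf 1)=\mathbf 1\otimes\mathbf 1$. Moreover, $\mathrm{Fr}$ descends to $M_\varepsilon\to M_1\otimes\mathcal O$.*

*Proof.* The parabolic Hopf subalgebra $U_{\mathfrak p}$ maps onto the Levi algebra $U_{\mathfrak m_+}\otimes U_{\mathfrak m_-}\otimes U_{\mathfrak a}$. By (4.1), $v_{\tau\alpha}=v_\alpha^{-1}$. So
$$E_{\tau\alpha}\mapsto-E_\alpha,\qquad F_{\tau\alpha}\mapsto-F_\alpha,\qquad h_{\tau\alpha}\mapsto-h_\alpha$$
defines a map $\omega\colon U_{\mathfrak m_-}\to U_{\mathfrak m_+}$ which is an anti-isomorphism of algebras and an isomorphism of coalgebras. Uniqueness of the quasi-$R$-matrix ([Lu3], 4.1.2) gives $(\omega\otimes\omega)\mathcal R_{\mathfrak m_-}=\mathcal R_{\mathfrak m_+}^{-1}$.

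Let $U_{\mathfrak a/\mathfrak i}$ be the algebra of continuous functions on the annihilator of $\mathfrak i$ in $\mathfrak a^*$. Put $M_0=U_{\mathfrak m_+}\otimes U_{\mathfrak a/\mathfrak i}$. An element $x\otimes y\otimes f$ of the Levi algebra acts by $m\otimes f'\mapsto x\,m\,\omega(y)\otimes ff'$. This makes $M_0$ a cyclic module coalgebra. The Levi $R$-matrix fixes $\mathbf 1\otimes\mathbf 1$, by the preceding identity and because the annihilator of $\mathfrak i$ is isotropic.

Set $M=U\otimes_{U_{\mathfrak p}}M_0$. By the PBW theorem it is topologically free, with the required specialization. In each simple factor, a term of $\mathcal R$ whose weight is outside the Levi root lattice has one leg which kills $M_0$. Thus $\mathcal R$ fixes $\mathbf 1\otimes\mathbf 1$. Finally, $\mathrm{Fr}$ preserves parabolic subalgebras, and commutes with the Levi projection, with $\omega$, and with restriction of functions. So it descends. ∎

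**4.4 Ševera's construction.** We use Theorem 1 of [Se], as follows. Let $N$ be a cocommutative coalgebra in a braided category, and $\Phi$ a braided comonoidal functor to a symmetric category. Suppose that the map $\Phi(N)\to1$ induced by the counit is invertible. Suppose also that the maps
$$\kappa_{X,Y}\colon\Phi(X\otimes N\otimes Y)\longrightarrow\Phi(X\otimes N)\otimes\Phi(N\otimes Y)$$
induced by the coproduct are invertible. *Then the coalgebra $\Phi(N\otimes N)$ is a Hopf algebra, with product $\Phi(1\otimes\epsilon\otimes1)\circ\kappa_{N,N}^{-1}$.* Here $N\otimes N$ is the braided tensor product of coalgebras.

**Theorem 4.5.** *For a standard Manin triple over $\mathbb Z_p$ as in §4.1, the Lie bialgebra $\mathfrak g$ has a quantized hyperalgebra with a quantum Frobenius morphism. Its formal group is $G$.*

*Proof.* (a) *The Hopf algebra.* Let $M=U/\mathcal I$ and $N$ be the coalgebras of Lemma 4.3 for $\mathfrak g$ and $\mathfrak g^*$. We work in the full subcategory of $U$-modules on the tensor powers of $N$. The coalgebra $N$ is cocommutative there, as one checks on its generator.

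Put $\Phi(X)=X/\overline{S(\mathcal I)X}$. This functor is comonoidal because $\mathcal I$ is a coideal. It is braided because $\mathcal R$ fixes $\mathbf 1\otimes\mathbf 1\in M\otimes M$ and $(S\otimes S)\mathcal R=\mathcal R$. Also, $\Phi(X)$ is the module of $U$-coinvariants of $M\otimes X$.

The map $D\to D/G\times D/G^*$ is an isomorphism of formal schemes. So $M\otimes N$ is free of rank one over $U$. Using the braiding, we get $\Phi(X\otimes N\otimes Y)\cong X\otimes Y$, which is topologically free.

We may therefore check the hypotheses of §4.4 at $\hbar=0$. There $\Phi$ takes $G$-coinvariants, and $N=\operatorname{Dist}(G)$ is the regular module. Under $x\otimes y\mapsto[x\otimes\mathbf 1\otimes y]$, the map $\kappa_{X,Y}$ becomes the identity, and so does $\Phi(N)\to1$. Thus $\mathfrak U=\Phi(N\otimes N)$ is a Hopf algebra. The map $y\mapsto[\mathbf 1\otimes y]$ identifies it with $N$ as an $R$-module, and identifies $\mathfrak U_1$ with the Hopf algebra $\operatorname{Dist}(G)$.

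(b) *The cobracket.* The tensor $r$ kills $\mathbf 1\otimes\mathbf 1$ for both coalgebras. So $r=r'+r''$, with $r'\in\mathfrak g\otimes\mathfrak g^*$ and $r''\in\mathfrak g^*\otimes\mathfrak g$. At $\hbar=0$ we have $[x\mathbf 1\otimes y]=-[\mathbf 1\otimes x_{\mathfrak g}y]$ for $x\in\mathfrak d$, where $x_{\mathfrak g}$ is the component in $\mathfrak g$. Hence the coproduct of $\mathfrak U$ is $(1-\hbar r'_{21})\Delta_N$ modulo $\hbar^2$.

Using $\Delta^{op}=\mathcal R\Delta\mathcal R^{-1}$ in $U$, we find that the cobracket of $a\in\mathfrak g$ is
$$-(r+r'_{21}-r')(a\mathbf 1\otimes\mathbf 1+\mathbf 1\otimes a\mathbf 1).$$
For dual bases $a_i$ of $\mathfrak g$ and $\xi_i$ of $\mathfrak g^*$, we have $-(r''+r'_{21})=\sum\xi_i\otimes a_i$. So the displayed element is $\sum[\xi_i,a]_{\mathfrak g}\otimes a_i=\delta(a)$.

(c) *The Frobenius map.* By (4.3) and Lemma 4.3, $\mathrm{Fr}$ is compatible with the braidings, the coalgebras and $\Phi$. It thus induces a Hopf morphism $\mathfrak U_\varepsilon\to\mathfrak U_1\otimes\mathcal O$. By (4.3), all $R$-matrices disappear when $\mathrm{Fr}$ is applied to one leg of a coproduct. Hence $(\mathrm{Fr}\otimes1)\Delta=(\mathrm{Fr}\otimes1)\Delta^{op}$ on $N_\varepsilon$, on $N_\varepsilon\otimes N_\varepsilon$ and on $\mathfrak U_\varepsilon$. So the transpose $\phi$ has central image.

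(d) *The congruence (2.2).* Consider first $U_\varepsilon^*$. Modulo $p$, both $\phi$ and $\operatorname{pw}$ are Hopf morphisms. It suffices to compare their transposes on generators of $U_\varepsilon$. We may thus restrict to the Hopf subalgebra generated by $U^0$ and the divided powers of one $E_\alpha$; the case of $F_\alpha$ is the same.

Its dual is topologically generated by the characters $e^\lambda$ and the functional $x(E_\alpha^{(m)}f)=\delta_{m,1}f(0)$. We have $\phi(e^\lambda)=e^{p\lambda}=(e^\lambda)^p$. The coproduct formula for divided powers gives
$$x^p(E_\alpha^{(m)}f)=\delta_{m,p}\,v_\alpha^{\pm p(p-1)/2}f(0)=\delta_{m,p}f(0),$$
so $x^p=\phi(x)$. This proves (2.2) for $U_\varepsilon^*$.

The congruence passes to the saturated subalgebra $N_\varepsilon^*$. It then passes to $(N_\varepsilon\otimes N_\varepsilon)^*$, which is topologically generated by two copies of $N_\varepsilon^*$. Finally it passes to the saturated subalgebra $\mathfrak U_\varepsilon^*$. ∎

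## § 5 Existence of quantum Frobenius morphisms and small quantum groups

**5.1 Summary.** We now combine §§3 and 4. We obtain a criterion in large characteristic, then a criterion over number fields, and finally the classification for simple Lie algebras in every characteristic $p\ge5$.

By Proposition 3.5(b) and Delorme's theorem, the following holds over $\mathbb C$:

$$\text{a Manin triple of dimension } 2n \text{ whose sandwiches are central is standard.}\tag{5.1}$$

For fixed $n$ there are finitely many choices of the root systems, subsets and bijections in §4.1. So (5.1) is a first-order sentence about the ground field. By the Lefschetz principle it holds over $\overline{\mathbb Q}$, and over all algebraically closed fields of sufficiently large characteristic.

**Theorem 5.2.** *For every $n$ there is a bound $p(n)$ with the following property. Let $\mathfrak g$ be an $n$-dimensional restricted Lie bialgebra over an algebraically closed field of characteristic $p>p(n)$. Then $\mathfrak g$ has a small quantum group if and only if its $p$-map extends to a $p$-map of $\mathfrak d$ which preserves $\mathfrak g^*$ and satisfies $(*)$.*

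*Proof.* Necessity is Theorem 3.4. Conversely, the triple is standard by Proposition 3.5(a) and (5.1). The $p$-map is bijective on $\mathfrak z$. It preserves the centreless algebra $\mathfrak z^\perp=\mathfrak d_+\oplus\mathfrak d_-$, so it is the usual $p$-map there.

Thus $\mathfrak h$ is a torus, with $\mathbb F_p$-form $\{x\in\mathfrak h\mid x^{[p]}=x\}$. By $(*)$, the invariant form is defined over $\mathbb F_p$. The two subspaces $\mathfrak i$ in (4.2) are the intersections of $\mathfrak g$ and $\mathfrak g^*$ with their respective $\mathfrak a$. They are $p$-stable, hence also defined over $\mathbb F_p$.

We lift these data to $\mathbb Z_p$. On each simple factor the form is given by one scalar, and (4.1) is a homogeneous integer linear system in these scalars. Only finitely many systems occur for given $n$, so their solutions lift when $p$ is large. Lift the form on $\mathfrak z$ arbitrarily, and lift the two Lagrangians $\mathfrak i$ by Hensel's lemma. Transversality persists. Now apply Theorem 4.5 and Lemma 2.4, and extend scalars. ∎

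**Theorem 5.3.** *Let $\mathfrak g$ be a Lie bialgebra over a number field, with a model over a ring of $S$-integers. The following are equivalent.*

*(a) The double $\mathfrak d$ is reductive.*

*(b) For infinitely many unramified primes, the completion of $\mathfrak g$ has a quantized hyperalgebra with a quantum Frobenius morphism.*

*(c) For infinitely many primes, the reduction of $\mathfrak g$ has a small quantum group, for some $p$-map.*

*Proof.* Assume (a). By (5.1), the triple becomes standard over a finite extension. Almost every prime $p$ which splits completely in that extension gives a standard triple over $\mathbb Z_p$. Theorem 4.5 then gives (b). Lemma 2.4 shows that (b) implies (c).

If (a) fails, Proposition 3.5(b) gives a noncentral sandwich over a finite extension. It remains a noncentral sandwich modulo almost all primes. At those primes, Theorem 3.4 and Proposition 3.5(a) exclude a small quantum group. So (c) fails. ∎

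**Theorem 5.4.** *Let $k$ be algebraically closed of characteristic $p\ge5$, and let $\mathfrak g$ be a simple Lie algebra over $k$ with a $p$-map. Then $u(\mathfrak g)$ lifts to a Hopf algebra over $W(k)[\varepsilon]$ if and only if $\mathfrak g$ is classical, or $\mathfrak g$ is the Witt algebra $W(1;\underline1)$ and $p\in\{5,7\}$.*

As usual, "classical" includes the five exceptional types and $\mathfrak{psl}_N$ with $p\mid N$.

*Proof.* (a) *Necessity.* By the classification theorem ([BW], [PS], [St]), the non-classical simple restricted Lie algebras are those in the table below. In their standard gradings, the top degree exceeds the depth, so the top component consists of sandwiches.

Let $\mathfrak v$ be the sum of $\mathfrak g_{>0}$ and the positive root spaces of $\mathfrak g_0$. It is a $p$-nilpotent subalgebra. Let $c$ be its codimension.

| $\mathfrak g$ | $n=\dim\mathfrak g$ | $c$ |
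|---|---|---|
| $W(m;\underline1)$ | $mp^m$ | $m(m+3)/2$ |
| $S(m;\underline1)^{(1)}$, $m\ge3$ | $(m-1)(p^m-1)$ | $m(m+3)/2-1$ |
| $H(2m;\underline1)^{(2)}$ | $p^{2m}-2$ | $m^2+3m$ |
| $K(2m+1;\underline1)^{(1)}$ | $p^{2m+1}$, less 1 if $p$ divides $m+2$ | $m^2+3m+2$ |
| Melikian, $p=5$ | $125$ | $8$ |

Suppose that one of these has a lift. By Lemma 2.2 and Theorem 3.4, $\mathfrak d$ is restricted and satisfies $(*)$. Its composition factors over $\mathfrak g$ are $\mathfrak g$ and $\mathfrak g^*$, so it has no centre. By Proposition 3.5(a), it has no nonzero sandwiches.

If $\mathfrak j$ were a proper nonzero ideal, the abelian ideal $\mathfrak j\cap\mathfrak j^\perp$ would vanish. Then $\mathfrak d=\mathfrak j\oplus\mathfrak j^\perp$, with both summands of dimension $n$. The algebra $\mathfrak g$ would project isomorphically onto one of them, giving a sandwich in $\mathfrak d$. So $\mathfrak d$ is simple, hence classical, of dimension $2n$. There are three cases.

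*Exceptional type.* Here $n\in\{7,26,39,124\}$. The table leaves only $W(1;\underline1)$ with $p=7$.

*Type $\mathfrak{psl}_N$ with $p\mid N$.* Here $2n=N^2-2$, so $n$ is odd and $n\equiv-1\pmod p$. No entry of the table has both properties.

*The remaining $\mathfrak{sl}_N$, $\mathfrak{so}_N$, $\mathfrak{sp}_N$.* Let $s$ be the rank. It is even, and $2n\le s(2s+1)$. The algebra $\mathfrak v$ consists of nilpotent matrices. By Engel's theorem, applied to isotropic flags in the last two types, it lies in the nilradical of a Borel subalgebra.

The inclusion is strict, since otherwise $\mathfrak g=\mathfrak g^\perp\subset\mathfrak v^\perp$ would lie in that Borel subalgebra. So $n-c<n-s/2$, whence $s\le2c-2$ and
$$n\le(c-1)(4c-3).$$
In the table, this leaves only $p=5$ and the algebras $W(1;\underline1)$, $H(2;\underline1)^{(2)}$, $W(2;\underline1)$ and the Melikian algebra. For the last three, $2n$ is $46$, $100$ and $250$. None of these has the form $N^2-1$ or $N(N-1)/2$. Only the Witt algebra remains.

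(b) *Classical algebras.* Lusztig's integral small quantum group, with $K_i^p=1$, lifts the restricted enveloping algebra of the simply connected Chevalley algebra ([Lu1]; [Lu2], §8). Its toral part is the algebra of all $\mathcal O$-valued functions on the weight lattice modulo $p$. This covers all cases except $\mathfrak{psl}_N$.

For $p\mid N$, the element $z=(\prod_iK_i^i-1)/\hbar$ is central and skew-primitive. Its values on weights are zero or units, so it generates the same ideal as a central idempotent. The quotient by $z$ is thus a free Hopf algebra. Since $z$ reduces to a generator of the centre of $\mathfrak{sl}_N$, this quotient lifts $u(\mathfrak{psl}_N)$.

(c) *The Witt algebra.* Let $p\in\{5,7\}$, and put $w_1=1$ and $w_2=w=(p-1)/2$. Over an algebraic closure of $\mathcal O[1/p]$, let $\mathcal T$ be the Hopf algebra generated by a group-like element $g$ and by $x_1,x_2$, with
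$$g^p=1,\qquad gx_ig^{-1}=\varepsilon^{w_i}x_i,\qquad\Delta x_i=x_i\otimes1+g\otimes x_i .$$
The braiding $q_{ij}=\varepsilon^{w_j}$ has Cartan type $B_2$ for $p=5$ and $G_2$ for $p=7$. Its Nichols algebra has dimension $p^{p-1}$. It is defined by the $p$-th powers of the root vectors and the Serre elements
$$r_1=(\operatorname{ad}x_1)^{w+1}x_2,\qquad r_2=(\operatorname{ad}x_2)^2x_1 .$$
These commute with $g$, because $2w+1=p$. They are skew-primitive, with nontrivial group-like parts $g_1=g^{w+2}$ and $g_2=g^3$.

We use the following case of the construction of Angiono and García Iglesias ([AG], §1.1; see also [GJ]). *For any scalars $\lambda_1,\lambda_2$, one obtains a Hopf algebra of dimension $p^p$ from $\mathcal T$ by imposing $r_i=\lambda_i(1-g_i)$ and then successively killing certain primitive elements.* These elements deform the $p$-th powers of the root vectors, and are primitive because $g^p=1$.

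Let $P=\mathcal O[t]/(t^p-1)$. As in [EW], the formulas
$$g(t)=\varepsilon t,\qquad x_i=t^{w_i}\,(g-1)/\hbar$$
make the scalar extension of $P$ a $\mathcal T$-module algebra. Each $r_i$ acts as a $g_i$-twisted derivation which sends $t$ to a multiple of $t$. So it acts as $\lambda_i(1-g_i)$ for some $\lambda_i$. Primitive elements act as derivations of a separable algebra, hence as zero. The action therefore factors through a Hopf algebra of dimension $p^p$.

Let $\mathfrak u$ be the $\mathcal O$-algebra generated by $(g-1)/\hbar$, $x_1$ and $x_2$ in $\prod_{m\ge0}\operatorname{End}(P^{\otimes m})$. Its rank is at most $p^p$. It thus embeds in a finite subproduct, and is finite free. The formulas for the generators show that it is a Hopf order in the Hopf image of the action.

The reduction of $\mathfrak u$ is generated by primitive elements, so it is $u(\mathfrak q)$ for some $\mathfrak q$ with $\dim\mathfrak q\le p$. The action gives a restricted morphism
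$$\mathfrak q\longrightarrow\operatorname{Der}\big(k[t]/(t^p-1)\big)=W(1;\underline1).$$
Put $e_j=t^{j+1}d/dt$ for $j\in\mathbb Z/p$, so that $[e_i,e_j]=(j-i)e_{i+j}$. The image contains $e_0,e_1,e_w$, and these generate the Witt algebra for $p=5,7$. That algebra has dimension $p$, so the morphism is an isomorphism. ∎

**5.5 Remarks.** (a) Theorem 5.3 gives quantum Frobenius morphisms for all Belavin–Drinfeld structures defined over $\overline{\mathbb Q}$, and for their duals. A triangular structure on a nonabelian $\mathfrak g$ has double $\mathfrak g\ltimes\mathfrak g^*$, which is not reductive. At almost all primes, no quantization of it has a quantum Frobenius morphism.

(b) For nonzero perfect $\mathfrak g$, the Hopf algebra $u(\mathfrak g)$ never lifts to $W(k)$ itself. After extending scalars to $\mathcal O$ the cobracket would vanish, and $\mathfrak g^*$ would be a noncentral abelian ideal of $\mathfrak d$. We make no claim about rings more ramified than $\mathcal O$.

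(c) The proof of Theorem 5.4 explains the two exceptions. The doubles of the Witt lifts are $\mathfrak{sp}_4$ in characteristic 5 and the Lie algebra of type $G_2$ in characteristic 7.

## List of Symbols

$\mathfrak d$, $Q$: §1.1. $C$: §1.2. $W$, $\mathcal O$, $\varepsilon$, $\hbar$: §1.4. $\operatorname{pw}$: Lemma 1.5. $\mathfrak u$, $A$, $I$: §2.1. $\phi$, $\mathfrak U$: §2.3. $A^\vee$: Lemma 2.5. $\Omega$: §3.1. $U$, $\mathcal R$, $\mathrm{Fr}$: §4.2.
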